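\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\Cp{\mathbb{C}_p}
\def\KK{\mathbb{K}}
\def\bK{\bar{K}}
\def\uK{\breve{K}}
\def\cO{\mathcal{O}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cD{\mathcal{D}}
\def\cP{\mathcal{P}}
\def\cH{\mathcal{H}}
\def\cW{\mathcal{W}}
\def\fu{\mathfrak{u}}
\def\fh{\mathfrak{h}}
\def\fn{\mathfrak{n}}
\def\ft{\mathfrak{t}}
\def\fa{\mathfrak{a}}
\def\ra{\rightarrow}

\title{The unipotent Albanese map and subvarieties of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kim proved that the $p$-adic unipotent Albanese map of a hyperbolic curve with good reduction has Zariski dense image. We determine how the image of the $\Cp$-points meets each subvariety of the target: it is dense in every hypersurface, and only finitely many points map into any subvariety of codimension at least two. In particular, two independent abelian integrals of the first kind have finitely many common zeros, and the Chabauty--Kim loci of a compact curve over $\Q$ are eventually finite even over $\Cp$.
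\end{abstract}

Raynaud's theorem on torsion points \cite{raynaud} can be read as a statement about $p$-adic integrals. Let $X$ be a compact curve of genus $g\geq 2$ over a $p$-adic field, with a base point $b$. The class of $x-b$ is torsion exactly when $\int_b^x\eta=0$ for every holomorphic form $\eta$. So the theorem says that these $g$ independent integrals have finitely many common zeros in $X(\Cp)$. A single integral has infinitely many. One may ask what happens with two of them, and whether the answer depends on the group law of the Jacobian at all. We will answer this for curves with good reduction, and for iterated integrals of any length.

Let $K$ be a finite extension of $\Q_p$, and let $\cO$ be the ring of integers of $\Cp$. Let $\cX'$ be a smooth proper curve over $\cO_K$ with geometrically connected fibers, let $\cD\subset\cX'$ be an \'etale divisor, possibly empty, and put $\cX=\cX'\setminus\cD$. We write $X',D,X$ for the generic fibers, assume that $X$ is hyperbolic, and fix $b\in\cX(\cO_K)$. Denote by $U_n$ the quotients of the De Rham fundamental group by its descending central series, indexed as in \cite{kim}, so that $U_2=H_1^{DR}(X)$. The unipotent Albanese map of \cite{kim} is compatible with finite extensions of $K$ and analytic on residue disks. It therefore gives a map
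$$j_n:\cX(\cO)\ra (U_n/F^0)(\Cp).$$
The target is an affine space, and the coordinates of $j_n$ are iterated Coleman integrals. Theorem 1 of \cite{kim} asserts that the image of $j_n$ is Zariski dense. Our main result is the following.

\begin{thm}
Let $n\geq 2$, and let $Z$ be an irreducible closed subvariety of $U_n/F^0$ over $\Cp$.

(a) If $Z$ has codimension at most one, then the image under $j_n$ of any residue disk meets $Z$ in a Zariski dense subset of $Z$.

(b) If $Z$ has codimension at least two, then $j_n^{-1}(Z)\subset\cX(\cO)$ is finite.
\end{thm}

Kim's theorem is the case of codimension zero. Part (b) says that the image of {\em every} infinite set of points has Zariski closure of codimension at most one, and part (a) says that every hypersurface does occur as such a closure. There is no restriction on $p$, on the ramification of $K$, or on the fields of definition of the points.

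We deduce (b) from a statement about the graph of $j_n$. For a closed subset $Z$ of $X\times U_n/F^0$, put
$$\Sigma(Z)=\{x\in\cX(\cO): (x,j_n(x))\in Z\}.$$

\begin{thm}
(a) If $Z\subset (X\times U_n/F^0)_{\Cp}$ is Zariski closed of codimension at least two, then $\Sigma(Z)$ is finite.

(b) Suppose that $Z$ runs over the $K$-rational fibers of a family of such subsets, parametrized by a $K$-scheme of finite type. Then the cardinality of $\Sigma(Z)$ is bounded, and all the points of all the $\Sigma(Z)$ are defined over a single finite extension of $K$.
\end{thm}

Kim's theorem has previously been strengthened in two directions. Hast \cite{hast} and Dogra \cite{dogra} obtained results of Ax--Schanuel type, which now form part of a general theory \cite{BCFN}. These concern intersections of positive dimension, whereas the points of $\Sigma(Z)$ are isolated. Betts \cite{betts} bounded the number of zeros of a function of $j_n$ among the points of the local ground field. There finiteness holds already in codimension one, because the set of points is compact. Over $\Cp$ there are infinitely many residue disks, and in each of them points can escape to the boundary.

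The closest results over $\Cp$ are abelian. Besides Raynaud's theorem, there are the theorems of Coleman \cite{coleman} on ramified torsion points and of Buium \cite{buium} on unramified ones, and their extensions to Mordell--Lang and Zilber--Pink problems by Dogra and Pandit \cite{DP1,DP2} and by Dogra and Saha \cite{DS}. In these works the points are constrained by algebraic subgroups or by groups of finite rank. As far as we know, Theorem 1(b) is new even for $n=2$ and an arbitrary linear subspace $Z$. On the global side, Zehavi \cite{zehavi} has recently proved Conjecture 1 of \cite{kim} for compact curves over $\Q$ and odd $p$, so that the Chabauty--Kim loci in $X(\Q_p)$ are eventually finite. Combined with his estimate, Theorem 1 shows that the same equations have finitely many solutions in $X(\Cp)$. This and other consequences are in section 5.

Here is an outline of the proof. We first determine, up to constants, the size of any function of $j_n$ on any of a standard system of subdisks. This shows that a highly ramified zero has many Galois conjugates near it at every scale. In codimension two, an auxiliary function would then have more zeros than its growth allows, so the ramification is bounded. Next, if infinitely many residue disks contributed, a limit of the points would satisfy a Frobenius equation over a large field, and we exclude this by a tangent space argument. Finally, points that are not algebraic over $K$ are treated with a derivation of $\Cp$.

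Several of the ideas have antecedents. The division into a ramified and an unramified step follows Raynaud, Coleman and Buium. The relation between growth and Frobenius slopes goes back to Dwork and is developed in \cite{CT,ohkubo}; for abelian integrals it appears in \cite{coleman}. We need a version uniform in the disk, and prove it directly. The auxiliary function is modelled on the estimates in codimension two of Nevanlinna theory \cite{NWY}. Frobenius equations over large fields were applied to torsion points by Scanlon \cite{scanlon}. The tangent space arguments descend from Ax \cite{ax} and \cite{BCFN}, and the derivation is constructed in the manner of Kirby \cite{kirby}.

\section{The Albanese map in local coordinates}

Fix $n$ and write $U=U_n$, $j=j_n$, $\fu=\mathrm{Lie}\,U$ and $N=\dim U$. Let $\pi$ be a uniformizer of $K$, let $q$ be the order of its residue field, and normalize $|p|=1/p$. Let $\uK\subset\Cp$ be the completed maximal unramified extension of $K$, with Frobenius automorphism $\sigma$. Finite-dimensional spaces carry the sup norm in a fixed $K$-basis, and $c,C$ denote positive constants whose values may change. The additive characters of $U$, or of $\fu$, are identified with the elements of $H^1_{DR}(X)$. We use repeatedly that a proper algebraic subgroup of a unipotent group is killed by a non-zero character.

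The special fiber of $\cX$ is covered by finitely many affine open sets $\cY\subset \cX$ with an \'etale coordinate $t:\cY\ra\mathbb{A}^1$. It suffices to work on one of them. Let $Y$ be its generic fiber, and let $A$ be the affinoid algebra obtained by completing $\cO(\cY)$ and inverting $p$. Let $\varphi$ be the $K$-linear lift of the $q$-power Frobenius with $\varphi(t)=t^q$. We use the same letter for its action on $\cY(\cO)$.

As in \cite{kim}, section 1, choose an algebraic section $p^H$ over $Y$ of the Hodge subtorsor of the canonical torsor of paths. Let $p^{cr}(x)$ be the Frobenius invariant path, and define $s:\cY(\cO)\ra U(\Cp)$ by $p^{cr}(x)s(x)=p^H(x)$. Then $j(x)=s(x)F^0$. The path $p^{cr}(x)$ is horizontal in $x$, and by uniqueness it is compatible with Galois conjugation and with Frobenius \cite{besser}. So $s$ is analytic on residue disks, commutes with $\mathrm{Gal}(\bK/K)$, and satisfies
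\begin{equation}\label{basic}
ds=s\,\omega,\qquad \phi(s(x))=s(\varphi x)\,G(x).
\end{equation}
Here $\omega\in\fu\otimes\Omega^1(Y)$ and $G\in U(A)$ express the connection and the Frobenius structure of the canonical torsor in the trivialization $p^H$, and $\phi$ is the Frobenius automorphism of $U$. For a character $\lambda$, the form $\lambda(\omega)$ represents $\lambda|_Y$ up to sign.

On $\fu^{ab}$, the map $\phi$ is the transpose of Frobenius on $H^1_{DR}(X)$. Hence all its eigenvalues on $\fu$ have absolute value at most one. Those of absolute value less than one define an ideal, corresponding to a normal subgroup $U_+$. We have
\begin{equation}\label{hodge}
U=U_+F^0.
\end{equation}
Indeed, this can be checked on the abelianization, where the image of $F^0$ is the annihilator of $F^1H^1_{DR}(X)$. It then says that $F^1H^1_{DR}(X)$ meets the unit root subspace trivially, which follows from weak admissibility.

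Let $I$ be the augmentation ideal of the enveloping algebra of $\fu$, and let $E_m$ be the quotient by $I^{m+1}$. The image of $U$ spans $E_m$, so the dual $R_m=E_m^*$ is a subspace of $\cO(U)$. It consists of the polynomials of weighted degree at most $m$ in exponential coordinates adapted to the central series, and it is stable under translations and under $\phi$. Fix generators of $\cO(Y)$, and let $\cP_d\subset\cO(Y\times U)$ be the tensor product of $R_d$ with the polynomials of degree at most $d$ in these generators. The restriction of $\cP_d$ to a subvariety $V$ has dimension of order $d^{\dim V}$. In particular $\dim\cP_d\geq cd^{N+1}$.

On $Y\times U$, with coordinates $(z,u)$, consider the $\fu$-valued form
$$\theta=du\,u^{-1}-u\,\omega\,u^{-1}.$$
Locally $\theta=d\gamma\,\gamma^{-1}$ with $\gamma=us(z)^{-1}$, so $d\theta=\frac12[\theta,\theta]$. The kernel of $\theta$ is spanned by an algebraic vector field $\xi$ lifting $d/dt$, whose integral curves are $z\mapsto(z,\gamma s(z))$ with $\gamma$ constant. There is a $d_0$ such that $\xi\cP_d\subset\cP_{d+d_0}$ for all $d$.

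Put $r=p^{-1/2}$ and $r_k=r^{1/q^k}$. For $x\in\cY(\cO)$, the function $w=t-t(x)$ identifies the residue disk of $x$ with the open unit disk, which is exhausted by the closed disks
$$B_k(x)=\{|w|\leq r_k\},\qquad k\geq 0.$$
For $z$ in the residue disk of $x$, put $T(x,z)=s(x)^{-1}s(z)$. Its image in $E_m$ is a sum of iterated integrals of $\omega$ of length at most $m$. The Taylor coefficients of $\omega$ form a bounded subset of $\fu\otimes A$, so $T(x,z)=\sum_iT_i(x)w^i$ with $T_i\in E_m\otimes A$ and $\|T_i\|\leq C_m(1+i)^m$. This series defines $T$ over any complete extension of $K$. After enlarging $C_m$, it gives
\begin{equation}\label{upper}
\|T(x,z)\|_{E_m}\leq C_m\,q^{mk}\qquad (z\in B_k(x)).
\end{equation}

Let $\cH$ be the completion of the function field $\uK(X)$ for the Gauss norm defined by the special fiber. It contains $A$, and $d/dt$ acts on it continuously.

\begin{lem}
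If $\lambda\in H^1_{DR}(X)\otimes\uK$ is non-zero, then $\lambda(\omega)$ has no primitive in $\cH$.
\end{lem}

{\em Proof.} Choose a non-empty \'etale divisor $\cD'\supset\cD$ over $\cO_{\uK}$, and represent $\lambda$ by a form $\eta$ regular on the affine curve $X'\setminus D'$. Up to sign, $\eta$ differs from $\lambda(\omega)$ by the differential of a rational function. So suppose that $\eta=dh$ with $h\in\cH$, scaled so that $|h|\leq1$.

At a closed point of the special fiber choose a local parameter $w$, taking it to be an equation for $\cD'$ if the point lies on $\cD'$. Then $h$ has an expansion $\sum_{i\in\mathbb{Z}}a_iw^i$ in the $p$-adic completion of $\cO_{\uK}((w))$. Since $dh=\eta$, we have $a_i=0$ for $i<0$ at points off $\cD'$, and $a_i=0$ for $i<-m$ at points of $\cD'$, where $m$ bounds the pole orders of $\eta$. Thus, modulo every power of $\pi$, $h$ is a global section of $\cO_{\cX'}(m\cD')$. By the theorem on formal functions, $h$ is a regular function on $X'\setminus D'$. Restriction to a dense open set is injective on $H^1_{DR}$, so $\lambda=0$. $\Box$

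\begin{lem}
Let $\cP\subset A\otimes\cO(U)$ be a finite-dimensional $K$-subspace. There is a $c>0$ such that
$$\sup_{z\in B_0(x)}|P(z,T(x,z))|\geq c\,\|P\|$$
for all $x\in\cY(\cO)$ and all $P\in\cP\otimes\Cp$.
\end{lem}

{\em Proof.} Suppose first that $x$ is defined over $\bK$. The differential field $\mathcal{F}=\mathrm{Frac}(A)\otimes_K\bK$ embeds in $\bK((w))$, and the coordinates of $T(x,\cdot)$ generate a Picard--Vessiot extension of it. The Galois group is a subgroup $H\subset U$, acting by left translation, and the transcendence degree is $\dim H$ (\cite{PS}, chapter 1). If $H\neq U$, a non-zero character $\lambda$ kills $H$, and $\lambda(T)\in\mathcal{F}$ is a primitive of $\lambda(\omega)$. Applying a suitable $K$-linear form $\bK\ra K$ contradicts Lemma 1. So $H=U$, and $P(z,T(x,z))$ is not identically zero for any non-zero $P\in\cP\otimes\bK$.

Now let $P_1,\ldots,P_e$ be a basis of $\cP$, and write $P_l(z,T(x,z))=\sum_ia_{il}(x)w^i$ with $a_{il}\in A$. We have shown that the vectors $(a_{i1},\ldots,a_{ie})$ span $A^e$ modulo every maximal ideal. So finitely many of them generate $A^e$. The coordinates of any $P\in\cP\otimes\Cp$ are therefore linear combinations of a fixed finite set of Taylor coefficients of $P(z,T(x,z))$, with multipliers bounded independently of $x$. Cauchy's inequalities finish the proof. $\Box$

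\section{Growth on residue disks}

In this section $m$ is fixed. Constants may depend on $m$, but not on $x$, $k$ or $f$.

\begin{prop}
For all $x\in\cY(\cO)$, $k\geq0$ and $f\in R_m\otimes\Cp$,
$$c\,\|f\circ\phi^{-k}\|\leq\sup_{z\in B_k(x)}|f(T(x,z))|\leq C\,\|f\circ\phi^{-k}\|.$$
\end{prop}

{\em Proof.} Write $E=E_m$ and denote the supremum by $S$. Define $G_0=1$ and $G_{k+1}=\varphi(G_k)\phi^k(G)$ in $E\otimes A$. The powers of $\phi$ are bounded, so $G_k$ is a product of elements $1+y$ with $y$ in a fixed bounded subset of the nilpotent ideal $I\otimes A$. By the ultrametric inequality, the $G_k^{\pm1}$ are bounded.

Put $x'=\varphi^kx$, and define a linear form on $E\otimes\Cp$ by
$$\mu(e)=(f\circ\phi^{-k})(G_k(x)^{-1}e).$$
Its norm is comparable to that of $f\circ\phi^{-k}$. Iterating (\ref{basic}) gives $\phi^k(s(z))=s(\varphi^kz)G_k(z)$, and hence
\begin{equation}\label{frob}
f(T(x,z)\,e)=\mu\big(T(x',\varphi^kz)\,G_k(z)\,\phi^k(e)\big)\qquad(e\in E\otimes\Cp).
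\end{equation}
With $w'=t-t(x')$, we have $w'\circ\varphi^k\equiv w^{q^k}$ modulo $p\,\cO[w]$. As $|p|<r$, the map $\varphi^k$ sends $B_k(x)$ into $B_0(x')$. The upper bound follows from (\ref{frob}) with $e=1$ and (\ref{upper}) with $k=0$.

For the lower bound we first remove the unit root part. Write $E=E^0\oplus E^+$ according as the eigenvalues of $\phi$ are units or not. Then $E^0$ is a subalgebra on which the negative powers of $\phi$ are also bounded, and $E^+$ is an ideal on which $\phi^k\ra0$. The projection $\epsilon:E\ra E^0$ is a ring homomorphism commuting with $\phi$. Put $G'_k=G_k\,\epsilon(G_k)^{-1}$. Then
$$G'_{k+1}=\varphi(G_k)\;\phi^k\big(G\,\epsilon(G)^{-1}\big)\;\varphi(\epsilon(G_k))^{-1},$$
and $G\,\epsilon(G)^{-1}\in 1+E^+\otimes A$. Therefore $G'_{k+1}-\varphi(G'_k)\ra0$.

Let $z\in B_k(x)$. Since $B_0(z)\subset B_k(x)$, Lemma 2 at the point $z$ shows that the linear form $e\mapsto f(T(x,z)e)$ has norm at most $CS$. Evaluate it at the bounded element $e=\phi^{-k}(\epsilon(G_k(z))^{-1})$. By (\ref{frob}),
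\begin{equation}\label{nounit}
\big|\mu\big(T(x',\varphi^kz)\,G'_k(z)\big)\big|\leq CS\qquad(z\in B_k(x)).
\end{equation}

Next we descend along $\varphi^k$. Because $t$ is \'etale, the completion of $\cO(\cY)$ is free over its image under $\varphi$, with basis $1,t,\ldots,t^{q-1}$. The coefficient of $1$ defines an operator $\psi$ on $A$ of norm one with $\psi\varphi=\mathrm{id}$. Write
$$G'_k=\sum_{0\leq i<q^k}t^i\,\varphi^k(g_i),\qquad v_k:=g_0=\psi^k(G'_k).$$
Then $v_{k+1}-v_k=\psi^{k+1}(G'_{k+1}-\varphi (G'_k))\ra0$, so $v_k$ converges to an element $v\in1+I\otimes A$.

The function in (\ref{nounit}) is $\sum_it^i\,(h_i\circ\varphi^k)$, where $h_i(z')=\mu(T(x',z')g_i(z'))$. On $B_k(x)$ the function $w^i(w'\circ\varphi^k)^l$ differs from $w^{i+lq^k}$ by a function of strictly smaller norm. So these functions, for $0\leq i<q^k$ and $l\geq0$, are orthogonal, with norms $r_k^ir^l\geq r^{l+1}$. The change of basis from the $t^i$ to the $w^i$ is invertible over $\cO$. Hence the norm of $\sum_i t^i(h_i\circ\varphi^k)$ on $B_k(x)$ is at least $r$ times the norm of each $h_i$ on $B_0(x')$. Taking $i=0$,
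$$\sup_{z'\in B_0(x')}|\mu(T(x',z')\,v_k(z'))|\leq CS.$$
Since $v$ is invertible, $\mu\mapsto\mu(u\,v(z'))$ embeds $E^*$ in $A\otimes\cO(U)$. By Lemma 2, the same supremum with $v$ in place of $v_k$ is at least $c\|\mu\|$. The two functions differ by at most $C\|\mu\|\,\|v_k-v\|$. This proves the lower bound for $k\geq k_0$, with $k_0$ independent of $x$ and $f$. For $k<k_0$ it follows directly from Lemma 2. $\Box$

\medskip

For a non-zero analytic function $h$ on the residue disk of $x$, let $|h|_k$ be its sup norm on $B_k(x)$, and let $\nu_k(h,x)$ be its number of zeros there, with multiplicity. Put $\rho=(1-1/q)\log(1/r)$, so that $\log (r_{k+1}/r_k)=\rho q^{-k}$. The theory of Newton polygons gives
\begin{equation}\label{jensen}
\rho\,q^{-k}\nu_k(h,x)\leq\log\frac{|h|_{k+1}}{|h|_k}\leq\rho\,q^{-k}\nu_{k+1}(h,x).
\end{equation}

\begin{prop}
Let $f\in R_m\otimes\Cp$ be non-zero, and let $x\in\cY(\cO)$.

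(a) $\nu_k(f\circ s,x)\leq Cq^k$ for all $k$.

(b) If $f$ is a function on $U/F^0$ and $f(s(x))=0$, then $\nu_k(f\circ s,x)\geq cq^k$ for all $k$.

(c) If $f$ is a non-constant function on $U/F^0$, then $f\circ s$ has infinitely many zeros in every residue disk.
\end{prop}

{\em Proof.} Put $f_x(u)=f(s(x)u)$. By Proposition 1, $|f\circ s|_k$ is comparable to $\|f_x\circ\phi^{-k}\|$. So $|f\circ s|_{k+1}\leq C|f\circ s|_k$, and (a) follows from (\ref{jensen}).

In case (b), $f_x$ is right $F^0$-invariant and $f_x(1)=0$. On the space of such functions, restriction to $E^+$ is injective, by (\ref{hodge}) and because $U_+$ maps into $1+E^+$. Let $\beta_k$ be the norm of the restriction of $f_x\circ\phi^{-k}$ to $E^+$. Then $\|f_x\|\leq C\beta_0$. Also $\beta_k\leq C\delta^l\beta_{k+l}$ for all $k,l\geq 0$, with a fixed $\delta<1$. The restriction of $f_x\circ\phi^{-k}$ to $E^0$ has norm at most $C\|f_x\|\leq C\beta_k$. Thus $|f\circ s|_k$ is comparable to $\beta_k$, and there is a fixed $l$ with $|f\circ s|_{k+l}\geq2|f\circ s|_k$ for all $k$. By (\ref{jensen}), $\nu_{k+l}\geq cq^k$. Since $\nu_k\geq1$ for every $k$, this proves (b).

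For (c), the argument just given shows that $f\circ s-f(s(x))$ is unbounded on the residue disk of $x$. So $f\circ s$ is unbounded, and by (\ref{jensen}) its numbers $\nu_k$ are unbounded. $\Box$

\section{Algebraic points}

In this section $Z$ ranges over the $K$-rational fibers of one family as in Theorem 2(b). Constants may depend on the family, but not on the fiber. Write $\Sigma=\Sigma(Z)\cap\cY(\cO)$. Let $\tilde Z$ be the inverse image of $Z$ in $Y\times U$, and let $\fa$ be its ideal. Then $\dim\tilde Z\leq N-1$, and the degree of $\tilde Z$ in a fixed affine embedding is bounded. A variety of dimension $a$ and degree $\Delta$ has Hilbert function at most $\Delta\binom{d+a}{a}$ \cite{chardin}, so
\begin{equation}\label{hilbert}
\dim\cP_d/(\cP_d\cap\fa)\leq Cd^{N-1}\qquad(d\geq1).
\end{equation}
The projection of $Z$ to $U/F^0$ is not dense, and its closure has bounded degree. So there is a fixed $m$ such that $\fa$ contains a non-zero function $f\in R_m$ on $U/F^0$. The points of $\Sigma$ are zeros of $f\circ s$, and hence are defined over $\bK$. The set $\Sigma$ is stable under $\mathrm{Gal}(\bK/K)$.

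Each residue disk contains a unique point $a$ for which $t(a)$ is a Teichm\"uller representative. We call it the center of the disk. It is unramified and satisfies $\varphi a=\sigma a$. For $x$ in the disk, let $\ell(x)$ be the least $k\geq 0$ with $x\in B_k(a)$.

\begin{prop}
The integers $\ell(x)$, for $x\in\Sigma$, are bounded independently of $Z$.
\end{prop}

{\em Proof.} Let $x\in\Sigma$, with center $a$ and $\ell=\ell(x)\geq1$. Let $e$ be the size of the orbit of $x$ under the inertia group. We have $r_{\ell-1}<|t(x)-t(a)|<1$, and $t(x)-t(a)$ lies in an extension of $\uK$ of degree $e$. So $r_{\ell-1}<|\pi|^{1/e}$, which gives $e\geq cq^\ell$.

For $k\leq\ell$, let $e_k$ be the number of points of the orbit in $B_k(x)$. The conjugates of $B_k(x)$ under inertia are $e/e_k$ disjoint disks inside $B_\ell(a)$. By Proposition 2, each contains at least $cq^k$ zeros of $f\circ s$, while $B_\ell(a)$ contains at most $Cq^\ell$. Hence there is a constant $c_1>0$ with
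\begin{equation}\label{cluster}
e_k\geq c_1q^k\qquad(0\leq k\leq\ell).
\end{equation}

Fix an integer $\kappa$ with $c_1\rho\kappa\geq2\log q$, and impose on $P\in\cP_d$ the conditions
$$\xi^iP\in\fa\qquad(0\leq i<\kappa d).$$
By (\ref{hilbert}), they amount to at most $C\kappa d\,(d+d_0\kappa d)^{N-1}=O(d^N)$ linear equations. Since $\dim\cP_d\geq cd^{N+1}$, we can fix $d$, independently of $Z$ and $x$, so that there is a non-zero solution $P$.

The function $h(z)=P(z,s(z))$ vanishes to order at least $\kappa d$ at each point of $\Sigma$. It equals $P_x(z,T(x,z))$, where $P_x(z,u)=P(z,s(x)u)$ is a non-zero element of $\cP_d\otimes\Cp$. On the disks around $x$, Lemma 2 and (\ref{upper}) give
$$|h|_0\geq c\|P_x\|,\qquad |h|_\ell\leq Cq^{d\ell}\|P_x\|.$$
On the other hand, (\ref{jensen}) and (\ref{cluster}) give
$$\log\frac{|h|_\ell}{|h|_0}\geq\sum_{k<\ell}\rho\,q^{-k}\,\kappa d\,e_k\geq2d\ell\log q.$$
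Therefore $q^{d\ell}\leq C/c$. $\Box$

\medskip

To bound the number of residue disks, we use the analytic self-map
$$\Phi(z,u)=(\varphi z,\ \phi(u)G(z)^{-1})$$
of $\mathrm{Sp}(A)\times U^{an}$. By (\ref{basic}) it satisfies $\Phi^*\theta=\phi\circ\theta$.

\begin{lem}
Let $\KK\supset\uK$ be a complete discretely valued field with uniformizer $\pi$ and algebraically closed residue field. Let $\sigma$ be an automorphism of $\KK$ extending that of $\uK$ and lifting the $q$-power map. Suppose that
$$y=(a,u)\in\cY(\cO_{\KK})\times U(\KK)$$
satisfies $\sigma y=\Phi y$, and that the reduction of $a$ is not algebraic over $\mathbb{F}_q$. Then for any $\bar{\KK}$-point $x$ of the residue disk of $a$, the point $y'=(x,uT(a,x))$ has transcendence degree at least $N$ over $\uK$.
\end{lem}

{\em Proof.} By a {\em chart} for $y$ we mean a $\uK$-affinoid space $W$, a morphism $\iota:W\ra(\mathrm{Sp}(A)\times U^{an})_{\uK}$, and a point $o$ of $W$ with values in a finite extension of $\KK$, such that $\iota(o)=y$. The tangent space $T_oW$ consists of the continuous $\uK$-derivations $\cO(W)\ra\bar{\KK}$ at $o$. To the chart we attach the subspace
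$$(\iota^*\theta)(T_oW)\subset\fu\otimes\bar{\KK}.$$
The fiber product of two charts is a chart, and its subspace is contained in both of theirs. So there is a smallest such subspace, which we denote by $\fh=\fh(y)$.

We claim that $\dim\fh$ is at most the transcendence degree of $y'$. Let $V$ be the Zariski closure of $y'$ over $\uK$. As $y'$ is its generic point, $\dim T_{y'}V=\dim V$. Let $W_0$ be an affinoid domain of $V^{an}$ lying over $\mathrm{Sp}(A)$ and containing $y'$, and choose $k$ with $|t(x)-t(a)|\leq r_k$. Map $W_0\times\{|w|\leq r_k\}$ to $\mathrm{Sp}(A)\times U^{an}$ by
$$(z,u',w)\mapsto(z',u'T(z,z')),$$
where $z'$ is the point of the residue disk of $z$ with $t(z')=t(z)+w$. This gives a chart for $y$. The map moves points along integral curves of $\xi$, so the pull-back of $\theta$ under it equals the pull-back under the projection to $W_0$. The claim follows, and it remains to show that $\fh$ is everything.

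Let $\tau$ be any extension of $\sigma$ to $\bar{\KK}$. Conjugating charts gives $\fh(\sigma y)=\tau\fh$, and composing charts with $\Phi$ gives $\fh(\Phi y)\subset\phi\fh$. By dimension, $\tau\fh=\phi\fh$. Since this holds for every $\tau$, the subspace $\fh$ is defined over $\KK$ and is a subobject of the isocrystal $(\fu\otimes\KK,\phi^{-1}\otimes\sigma)$. By the Dieudonn\'e--Manin classification, base change from $\uK$ to $\KK$ is an equivalence on isocrystals. Hence $\fh$ is defined over $\uK$.

Choose a chart realizing $\fh$. Dividing $\cO(W)$ by the kernel of $o$ does not enlarge the subspace, so we may assume that $\cO(W)$ is a domain on which $o$ is injective. If $\mu$ is a $\uK$-linear form on $\fu\otimes\uK$ killing $\fh$, then $\mu(\iota^*\theta)$ vanishes at the generic point $o$, and hence on the smooth locus of $W$. So does its differential, and the equation $d\theta=\frac12[\theta,\theta]$ shows that $\mu$ kills $[\fh,\fh]$. Thus $\fh$ is a subalgebra.

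If it is proper, it is killed by a non-zero character $\lambda$ over $\uK$. After shrinking $W$ to a smooth affinoid subdomain containing $o$, the equation $\lambda(\iota^*\theta)=0$ says that the pull-back of $\lambda(\omega)$ is $dh$ for some $h\in\cO(W)$. The reduction of $a$ is transcendental, so evaluation at $a$ extends to an isometric embedding $\cH\ra\KK$. The $\cH$-affinoid algebra $\cO(W)\hat\otimes_{A\hat\otimes\uK}\cH$ is therefore non-zero, and its quotient by a maximal ideal is a finite extension $\cH'$ of $\cH$. The derivation $d/dt$ extends continuously to $\cH'$, and the image of $h$ in $\cH'$ is a primitive of $\lambda(\omega)$. Its normalized trace to $\cH$ contradicts Lemma 1. $\Box$

\begin{prop}
Only finitely many residue disks meet the union of the sets $\Sigma$.
\end{prop}

{\em Proof.} Suppose that $x_i\in\Sigma(Z_i)\cap\cY(\cO)$, $i=1,2,\ldots$, lie in distinct residue disks, with centers $a_i$. By Proposition 3 we have $x_i\in B_\ell(a_i)$ for a fixed $\ell$. By Proposition 2(a), the degrees of the $x_i$ over $\uK$ are bounded. The elements $s(a_i)\in U(\uK)$ solve the equations
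\begin{equation}\label{lang}
\phi(u)=\sigma(u)\,G(a_i),
\end{equation}
but they need not be bounded. We first replace them by bounded solutions.

On each graded piece of the central series of $\fu\otimes\uK$, the continuous $K$-linear map $\phi-\sigma$ is surjective, by Dieudonn\'e--Manin, and hence open. The $G(a_i)$ are bounded. Solving step by step along the central series, we obtain a bounded sequence $u_i\in U(\uK)$ of solutions of (\ref{lang}). Then $\gamma_i=s(a_i)u_i^{-1}$ satisfies $\phi\gamma_i=\sigma\gamma_i$. So all the $\log\gamma_i$ lie in $(\fu\otimes\uK)^{\phi=\sigma}$, which has finite dimension over $K$. Put
$$y_i=(a_i,u_i),\qquad y_i'=(x_i,u_iT(a_i,x_i))=(x_i,\gamma_i^{-1}s(x_i)).$$
Both sequences are bounded, and $\sigma y_i=\Phi y_i$.

Fix a non-principal ultrafilter on the indices. The bounded sequences in $\Cp$, modulo those tending to zero along it, form a complete valued field. Let $\KK$ be the subfield given by sequences in $\uK$, with $\sigma$ acting termwise. It is complete with uniformizer $\pi$, and its residue field is an ultrapower of $\bar{\mathbb{F}}_q$. Our sequences define points $y=(a,u)$ and $y'=(x,uT(a,x))$. The first is defined over $\KK$ and satisfies $\sigma y=\Phi y$. The reduction of $a$ is transcendental because the reductions of the $a_i$ are distinct. The point $x$ is algebraic over $\KK$, because the $t(x_i)$ satisfy monic equations of bounded degree over $\cO_{\uK}$. By Lemma 3, $y'$ has transcendence degree at least $N$ over $\uK$.

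Now fix $d$, and let $\fa_i$ be the ideal of $\tilde Z_i$. The functions $P(z,\gamma_iu)$, for $P\in\cP_d\cap\fa_i$, span a subspace $L_i\subset\cP_d\otimes\uK$ that vanishes at $y'_i$. The action of $\gamma_i$ on $\cP_d$ is polynomial in $\log\gamma_i$. So the Pl\"ucker coordinates of all the $L_i$ can be taken in one finite-dimensional $K$-subspace of $\uK$. After scaling by powers of $\pi$, the Pl\"ucker vectors lie in a compact set not containing zero. Hence the $L_i$ converge along the ultrafilter to a subspace of $\cP_d\otimes\uK$. This subspace vanishes at $y'$, and by (\ref{hilbert}) it has codimension at most $Cd^{N-1}$. Since this holds for every $d$, the Zariski closure of $y'$ over $\uK$ has dimension at most $N-1$, a contradiction. $\Box$

\medskip

{\em Proof of Theorem 2(b).} By Propositions 3 and 4, the sets $\Sigma$ lie in a fixed finite union of disks $B_\ell(a)$. They consist of zeros of $f\circ s$, so Proposition 2(a) bounds their cardinality. As they are Galois stable, their points have bounded degree over $K$. Finally, $K$ has only finitely many extensions of bounded degree. $\Box$

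\section{Transcendental points}

We call a point of $\cY(\cO)$ transcendental if it is not defined over $\bK$. If $y$ is a point of a $\bK$-variety with values in a field, and $\partial$ is a $\bK$-derivation of that field, we write $\partial y$ for the tangent vector $P\mapsto\partial(P(y))$.

\begin{lem}
Let $\Sigma\subset\cY(\cO)$ be a countable set of transcendental points. There is a $\bK$-derivation $\partial$ of $\Cp$ such that $\partial t(x)\neq0$ and $\theta(\partial(x,s(x)))=0$ for all $x\in\Sigma$.
\end{lem}

{\em Proof.} Let $\Xi$ be the quotient of the space of K\"ahler differentials $\Omega_{\Cp/\bK}$ by the components of the pull-backs of $\theta$ to the points $(x,s(x))$, $x\in\Sigma$. We need a linear form on $\Xi$ that is non-zero on every $dt(x)$. It suffices to show that each $dt(x)$ is non-zero in $\Xi$. For then we can choose a basis of their span, and send it to elements of $\Cp$ that are algebraically independent over the countable field generated by the coordinates of the $dt(x)$.

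A relation $dt(x)=0$ in $\Xi$ would involve finitely many points $x=x_1,\ldots,x_e$. They lie in closed subdisks of their residue disks, and we can take these subdisks, with the restrictions of $s$ to them, to be defined over a finite extension $K'$ of $K$. Let $A'\subset\Cp$ be the image of the affinoid algebra of their product under evaluation at $(x_1,\ldots,x_e)$. By Noether normalization, $A'$ is finite over a Tate algebra. The partial derivatives of this Tate algebra extend to $\mathrm{Frac}(A')$. An element killed by all of them has minimal polynomial with constant coefficients, so it is algebraic over $K'$. Hence one of them, say $\delta$, has $\delta t(x)\neq0$.

The derivation $\delta$ maps $A'$ into a finite $A'$-module, so it obeys the chain rule for convergent power series (\cite{FP}, section 3.6). By (\ref{basic}), $\theta(\delta(x_i,s(x_i)))=0$ for all $i$. Any extension of $\delta$ to $\Cp$ contradicts the assumed relation. $\Box$

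\begin{prop}
Let $\Sigma\subset\cY(\cO)$ be a countably infinite set of transcendental points. Suppose that the Zariski closure $W$ of $\{(x,s(x)):x\in\Sigma\}$ in $(Y\times U)_{\Cp}$ is irreducible. Then $\dim (W\cdot F^0)\geq N$.
\end{prop}

{\em Proof.} Note that $W$ dominates $Y$. We may assume $W\neq Y\times U$. Take $\partial$ as in Lemma 4.

We first extend $\partial$ to $\Cp(W)$. For $P$ in the ideal of $W$, let $P^\partial$ be obtained by applying $\partial$ to the coefficients. At $y=(x,s(x))$ with $x\in\Sigma$, we have
$$P^\partial(y)+\partial t(x)\,(\xi P)(y)=0.$$
The ideal is not stable under $\xi$, since otherwise $P(z,s(z))$ would vanish identically on a disk for each of its elements, contrary to Lemma 2. Choose $P_0$ in it with $\xi P_0\neq 0$ on $W$, and put $\alpha=-P_0^\partial/\xi P_0\in\Cp(W)$. Then $\alpha(y)=\partial t(x)$ on a dense set of points. So $\alpha\neq0$, and $P\mapsto P^\partial+\alpha\,\xi P$ defines a derivation of $\Cp(W)$. For it, the generic point $y$ of $W$ satisfies $\partial y=\alpha\xi$.

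The variety $W$ is defined over a field $L$ of finite transcendence degree over $\bK$. Fix an integer $m\geq2$ larger than this degree. Let $M$ be an algebraic closure of $\Cp(W^m)$, with the induced derivation $\partial$, and let $M_0\supset\bK$ be its algebraically closed field of constants. We have independent generic points $y_i=(x_i,u_i)\in W(M)$, $1\leq i\leq m$, with
$$\theta(\partial y_i)=0,\qquad\partial x_i\neq0.$$
Put $\ft_i=\theta(T_{y_i}W)\subset\fu\otimes M$. Let $\cW\subset(Y\times U)^m$ and $V\subset X^m$ be the Zariski closures over $M_0$ of $(y_i)$ and $(x_i)$. Let $\Theta$ be the $\fu^m$-valued form on $\cW$ given by $\theta$ in each factor, and let $\fh\subset\fu^m\otimes M$ be its image at the generic point $(y_i)$.

The elements of $\fh$ are the vectors $(\theta(\delta y_i))_i$, for $\delta$ an $M_0$-derivation of $M$. If $\delta$ kills $L$, such a vector lies in $\bigoplus\ft_i$. So $\fh\cap\bigoplus\ft_i$ has codimension less than $m$ in $\fh$. Consequently, for any subspace $\fn$ of $\fu\otimes M$,
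\begin{equation}\label{some}
\fn^m\subset\fh\quad\Longrightarrow\quad\fn\subset\ft_i\ \mbox{ for some }i.
\end{equation}

We now relate $\fh$ to monodromy. Contraction with $\partial$ kills $\Theta$, and therefore also $d\Theta=\frac12[\Theta,\Theta]$. By Cartan's formula, the Lie derivative along $\partial$ kills the components of $\Theta$ in $\Omega_{M/M_0}$. The space of $M$-linear relations among these components, which is the annihilator of $\fh$, is thus stable under $\partial$. So $\fh$ is defined over $M_0$. As in Lemma 3, it is then a subalgebra. Let $H\subset U^m$ be the corresponding subgroup.

Embed $M_0$ in $\C$. On the universal cover of the smooth locus of $\cW$, write $(u_i)=\gamma\cdot(T_i)$, where the $T_i$ are solutions of $dT=T\omega$ in the $m$ factors, normalized so that $\gamma=1$ at a base point. Since $d\gamma\,\gamma^{-1}=\Theta$, the function $\gamma$ takes values in $H$. The $u_i$ are single-valued, so the monodromy of $(T_i)$ lies in $H$. A dominant map of smooth varieties has image of finite index on fundamental groups, and a subgroup of a unipotent group has the same Zariski closure as its subgroups of finite index. Thus, for any smooth dense open $V^\circ\subset V$, the group $H$ contains a conjugate of the image of
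$$\pi_1(V^\circ)\ra\pi_1(X(\C))^m\ra U(\C)^m.$$

If $\fh$ is everything, then $\dim W\geq N$ by (\ref{some}), and we are done. Otherwise a non-zero character kills $H$, so $H_1(V^\circ,\Q)\ra H_1(X^m,\Q)$ is not surjective. Let $X\ra J$ be the map to the generalized Jacobian, which is an isomorphism on $H_1$. It follows that the image of $V$ lies in a coset of a proper semi-abelian subvariety of $J^m$. This subvariety is defined over $\bK$, being the closure of its torsion points. So there are homomorphisms $g_i:J\ra Q$ of semi-abelian varieties over $\bK$, not all zero, with $\sum g_i(x_i)\in Q(M_0)$. For every invariant form $\eta$ on $Q$,
$$\sum_i(g_i^*\eta)(\partial x_i)=0.$$
The $i$-th term lies in $\Cp(y_i)$, and these fields are algebraically independent over $\Cp$. So each term lies in $\Cp$.

Consider the forms $\eta'$ on $X_{\bK}$ with $\eta'(\partial x_i)\in\Cp$. Neither this condition nor the value depends on $i$. These forms make up a space of dimension at most one, because the ratio of two of them is a rational function taking a value in $\Cp$ at the generic point $x_i$. Hence a non-zero $g_i$ has one-dimensional image. We obtain a non-constant map $g:X\ra\Gamma$ over $\bK$, where $\Gamma$ is $\mathbb{G}_m$ or an elliptic curve, such that $(g^*\eta)(\partial x_i)$ is independent of $i$ for a non-zero invariant form $\eta$ on $\Gamma$. Therefore
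$$c_i=g(x_i)-g(x_1)\in\Gamma(M_0).$$
As $V$ is not a point, it is a component of the curve in $X^m$ defined by $g(z_i)=g(z_1)+c_i$. For $i\neq i'$, the difference $c_i-c_{i'}$ is not defined over $\bK$, since $x_i$ and $x_{i'}$ are independent.

We compute enough of the monodromy of this curve. Choose a finite set $\Delta\subset\Gamma(\bK)$ such that $X^\circ=g^{-1}(\Gamma\setminus\Delta)$ is finite \'etale over $\Gamma\setminus\Delta$. The sets $\Delta-c_i$ are disjoint. Let $\Gamma^\circ$ be the complement of their union, and let $V^\circ$ be the part of $V$ above it, which is a connected covering. The translations by the $c_i$ give a map
$$\pi_1(\Gamma^\circ)\ra\pi_1(\Gamma\setminus\Delta)^m.$$
The kernel of $\pi_1(\Gamma\setminus\Delta)\ra\pi_1(\Gamma)$ is generated by conjugates of small loops around points of $\Delta$. Such a loop in the $i$-th factor can be drawn in $\Gamma^\circ$, and it is then trivial in the other factors. So the image contains the product of these kernels. A loop in $\Gamma^\circ$ lifts to a loop in $V^\circ$ as soon as all its $m$ images lift to loops in $X^\circ$. Since $\pi_1(X^\circ)\ra\pi_1(X)$ is surjective, the image of $\pi_1(V^\circ)$ in $\pi_1(X)^m$ contains
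$$\ker(\pi_1(X)\ra\pi_1(\Gamma))^m.$$
Let $\fn$ be the kernel of $\fu\ra H_1^{DR}(\Gamma)$. It is an ideal, so we have shown that $\fn^m\subset\fh$. By (\ref{some}), $\fn\subset\ft_i$ for some $i$.

To finish, compose $\theta$ with the differential of the multiplication map $W\times F^0\ra Y\times U$ at $(y_i,1)$. The image is $\ft_i+\mathrm{Ad}(u_i)\mathrm{Lie}\,F^0$. A linear form killing this image kills $\fn$, so it is a character in $g^*H^1_{DR}(\Gamma)$. It also lies in $F^1H^1_{DR}(X)$. By strictness of the Hodge filtration, it is a multiple of $\lambda=[g^*\eta]$. But $\lambda(\theta)=d\lambda(u)-\lambda(\omega)$ does not vanish on $W$. Otherwise, restricting to a curve in $W$ that dominates $Y$ and taking a trace, we would find that $\lambda(\omega)$ is exact. So the image is all of $\fu\otimes M$, and $\dim(W\cdot F^0)\geq N$. $\Box$

\medskip

{\em Proof of Theorem 2(a).} The points $(x,j(x))$, for the algebraic $x\in\Sigma(Z)$, are defined over $\bK$. Their Zariski closure is therefore defined over a finite extension of $K$, and it is contained in $Z$. By Theorem 2(b) over that extension, they are finite in number.

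Suppose that $\Sigma(Z)$ contains infinitely many transcendental points. Choose countably many of them in one $\cY(\cO)$, and pass to an infinite subset whose graph under $s$ has irreducible closure $W$. Then $W\cdot F^0$ lies in the inverse image of $Z$ in $Y\times U$, which has dimension at most $N-1$. This contradicts Proposition 5. $\Box$

\medskip

{\em Proof of Theorem 1.} Part (b) is Theorem 2(a) for $X\times Z$. If $Z$ is a hypersurface, it is the zero set of a non-constant function on the affine space $U/F^0$. By Proposition 2(c), every residue disk contains infinitely many points mapping to $Z$. By (b), their images do not lie in a proper closed subset of $Z$. Finally, a set whose closure contains every hypersurface is dense. $\Box$

\section{Comments I}

For $n=2$, the map $j$ is, up to sign, integration of the forms in $H^0(X',\Omega(\log D))$. Theorem 1(b) then answers the question with which we began.

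\begin{cor}
Let $\eta_1,\eta_2\in H^0(X',\Omega(\log D))\otimes\Cp$ be linearly independent, and let $c_1,c_2\in\Cp$. The equations
$$\int_b^x\eta_1=c_1,\qquad\int_b^x\eta_2=c_2$$
have finitely many solutions $x\in\cX(\cO)$.
\end{cor}

For compact $X$ with good reduction, this contains Raynaud's theorem. More generally, it shows that $X$ has finite intersection with any subgroup of $J(\Cp)$ whose logarithms span a $\Cp$-space of dimension at most $g-2$. Such a subgroup may have infinite rank.

In genus zero we obtain non-vanishing results for Coleman's polylogarithms.

\begin{cor}
Let $Q\in\Cp[z,y_1,\ldots,y_m]$ be non-zero. Then
$$Q(\zeta,\mathrm{Li}_1(\zeta),\ldots,\mathrm{Li}_m(\zeta))\neq0$$
for all but finitely many roots of unity $\zeta$ whose order is not a power of $p$.
\end{cor}

{\em Proof.} Take $\cX=\mathbb{P}^1\setminus\{0,1,\infty\}$, over a field $K$ for which it has an integral point. The roots of unity in question lie in $\cX(\cO)$. Here $F^0$ is trivial, and $\log,\mathrm{Li}_1,\ldots,\mathrm{Li}_m$ are the pull-backs of a system of coordinates on the polylogarithmic quotient of $U_{m+1}$. So the equations $\log=0$ and $Q=0$ define a subset of codimension at least two in $X\times U_{m+1}$, and Theorem 2(a) applies. $\Box$

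\medskip

Now let $X$ be a compact curve of genus $g\geq2$ over $\Q$ with a rational base point, and let $p$ be an odd prime of good reduction. Let $G_S$ be the Galois group of $\Q$ with ramification restricted to $p$, $\infty$ and the bad primes. Let $Z_n\subset U_n/F^0$ be the Zariski closure of the image of the Selmer variety $H^1_f(G_S,U_n^{et})$ of \cite{kim}.

\begin{cor}
For all sufficiently large $n$, the set $j_n^{-1}(Z_n)\subset X(\Cp)$ is finite.
\end{cor}

{\em Proof.} Let $L_i$ be the $i$-th graded piece of the central series of the unipotent \'etale fundamental group, and put $d_i=\dim L_i$. We take the following from \cite{kim}, section 3. One has $d_i\sim(g+\sqrt{g^2-1})^i/i$, and $F^0$ has dimension at most $g^i$ on the corresponding De Rham piece. The Selmer variety has dimension at most $\sum_{i<n}\dim H^1(G_S,L_i)$. Finally,
$$\dim H^1(G_S,L_i)=\dim L_i^-+\dim H^2(G_S,L_i),$$
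where the minus eigenspace $L_i^-$ of complex conjugation has dimension $d_i/2$ for odd $i$. Zehavi (\cite{zehavi}, Theorem 1.4) proves that
$$\dim H^2(G_S,L_i)\leq C\,d_i\,i^{-1/(2g^2+g+1)}.$$
Using the trivial bound $\dim L_i^-\leq d_i$ for even $i$, we find that $Z_n$ has codimension at least
$$\frac12\sum_{i<n,\ i\ \mathrm{odd}}d_i\ -\ o(d_n).$$
This tends to infinity, so Theorem 1(b) applies. $\Box$

\section{Comments II}

The Hodge filtration is not needed for Zariski density, which holds for $s$ as well as for $j$. It is needed for Theorem 1. If $\lambda$ is a non-zero class in the unit root subspace of $H^1_{DR}(X)$, then Proposition 1 shows that $\lambda\circ s$ is bounded on each residue disk. The image of that disk under $s$ therefore misses some hypersurfaces of $U$ altogether. By (\ref{hodge}), no non-constant function on $U/F^0$ behaves in this way.

Three limitations should be recorded. The bound in Theorem 2(b) depends on the field of definition of $Z$, since the proof counts Galois conjugates. We do not know whether there is a bound depending only on $X$, $n$ and the degree of $Z$. The proof of Proposition 4 uses an ultrafilter, so it gives no explicit bound on the number of residue disks. Finally, we have kept to the setting of \cite{kim}, that of integral points on a curve with good reduction. Bad reduction would require an analogue of section 2 for annuli.

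\end{document}
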